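\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}

\title{Kolmogorov equations for the $\Phi^4_3$ measure on the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an arbitrary continuum and infinite volume limit $\mu$ of the periodic lattice $\Phi^4_3$ measures, at any coupling constant and any mass.
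We prove that the gradient form of $\mu$ on $\Rset^3$ is closable and that the associated Kolmogorov equation for measures is well posed with cylinder test functions.
We deduce that the stationary lattice Langevin dynamics converge to a reversible Markov process determined by $\mu$ alone.
This process is ergodic up to and including the critical point, approached from the high temperature side.
No solution theory for singular stochastic PDEs is used.
\end{abstract}

\section{Introduction}
Let $\eps_n\to0$ and $L_n\to\infty$ be such that $\eps_n\le1\le L_n$ and $L_n/\eps_n$ is an even integer.
We represent the points of the torus $\mathbb T_n=\eps_n\Zset^3/L_n\Zset^3$ in $(-L_n/2,L_n/2]^3$ and write $\int dx$ for $\eps_n^3\sum_{x\in\mathbb T_n}$.
Let $H_n$ be the space of real functions on $\mathbb T_n$, with inner product $\la v,w\ra=\int vw\,dx$ and norm $|\cdot|$.
Let $\Delta_n$ be the nearest neighbour Laplacian and $\Gamma_n$ the convolution kernel of $(1-\Delta_n)^{-1}$.
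The lattice $\Phi^4_3$ measure is the probability measure
\begin{equation}\label{e.mu}
\mu_n(d\phi)\propto\exp\Big(\frac12\la\phi,\Delta_n\phi\ra-\int\Big(\frac\lambda4\phi^4+\frac{b_n}2\phi^2\Big)dx\Big)d\phi
\end{equation}
on $H_n$, where $b_n=a_n-3\lambda\Gamma_n(0)+6\lambda^2\int\Gamma_n^3dx$. It is reversible for the equation
\begin{equation}\label{e.sde}
dX^n=\big(\Delta_nX^n-\lambda(X^n)^3-b_nX^n\big)dt+\sqrt2\,dW,
\end{equation}
where $W$ is a standard Brownian motion in $H_n$.
We denote by $\{P^n_t\}_{t\ge0}$ the transition semigroup of \eqref{e.sde} and by $\cE_n(u)=\int|Du|^2d\mu_n$ its Dirichlet form.

Set $\cD=C_c^\infty(\Rset^3)$, and identify $\phi\in H_n$ with the distribution $\phi(h)=\int\phi h\,dx$, $h\in\cD$.
We denote by $\cC$ the algebra of {\em cylinder functions}
$$
f(\phi)=F(\phi(h_1),\dots,\phi(h_k)),\qquad F\in C_b^\infty(\Rset^k),\quad h_1,\dots,h_k\in\cD,
$$
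and we set $Df=\sum_i\partial_iF\,h_i\in L^2(\Rset^3)$. Throughout the paper we assume

\begin{Hypothesis}\label{h.1}
\begin{itemize}
\item[(i)] $\lambda>0$ and $(a_n)$ is a bounded real sequence;
\item[(ii)] $\mu$ is a probability measure on $\cD'$, endowed with the $\sigma$-algebra generated by $\cC$, and $\int fd\mu_n\to\int fd\mu$ for all $f\in\cC$.
\end{itemize}
\end{Hypothesis}

The tightness theorem of \cite{GH} provides such sequences for every coupling constant and every mass.
The measure $\mu$ may be critical or have long range order.

The classical approach to stochastic quantization \cite{AR} starts from the form
\begin{equation}\label{e.form}
\cE(f,g)=\int\la Df,Dg\ra_{L^2(\Rset^3)}\,d\mu,\qquad f,g\in\cC.
\end{equation}
We are concerned with two questions: whether \eqref{e.form} is closable, and whether its closure describes the limit of \eqref{e.sde}.
We answer them by observing the field in white noise.
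Let $\phi$ have law $\mu$, let $\xi$ be an independent white noise on $\Rset^3$, and set
$$
Y_s=s\phi+\sqrt s\,\xi,\qquad V_s(u)=\EE\big(u(\phi)-\EE[u(\phi)\,|\,Y_s]\big)^2,\qquad u\in L^2(\mu),\ s>0.
$$
We say that $u_n\in L^2(\mu_n)$ converges {\em weakly} to $u\in L^2(\mu)$ if the norms of the $u_n$ are bounded and $\int u_nfd\mu_n\to\int ufd\mu$ for all $f\in\cC$.
Our first result is the following.

\begin{Theorem}\label{t.1}
\begin{itemize}
\item[(i)] The form \eqref{e.form} is well defined and closable in $L^2(\mu)$. We denote its closure by $(\cE,D(\cE))$.
\item[(ii)] A function $u\in L^2(\mu)$ belongs to $D(\cE)$ if and only if $\liminf_{s\to\infty}sV_s(u)<\infty$. In this case $\cE(u)=\lim_{s\to\infty}sV_s(u)$.
\item[(iii)] If $u_n$ converges weakly to $u$ and $\liminf_n\cE_n(u_n)<\infty$, then $u\in D(\cE)$ and $\cE(u)\le\liminf_n\cE_n(u_n)$.
\end{itemize}
\end{Theorem}

Statement (iii) is a core property: every limit of lattice functions of bounded energy can be approximated in energy by cylinder functions.
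The closure is a Dirichlet form. We denote its generator by $K$ and its symmetric Markov semigroup by $\{P_t\}_{t\geq0}$.

\begin{Definition}\label{d.1}{\em
A family of measures $\rho_t\mu$, $t\ge0$, is a {\em solution of the measure equation} if $t\mapsto\rho_t$ is weakly continuous in $L^2(\mu)$, $\rho_t\in D(\cE)$ for almost all $t$, $\int_0^T\cE(\rho_t)dt<\infty$ for all $T>0$, and
\begin{equation}\label{e.meas}
\int f\rho_t\,d\mu-\int f\rho_0\,d\mu=-\int_0^t\cE(\rho_r,f)\,dr,\qquad t\ge0,\ f\in\cC.
\end{equation}}
\end{Definition}

\begin{Theorem}\label{t.2}
For any $\rho_0\in L^2(\mu)$ the measure equation has a unique solution, given by $\rho_t=P_t\rho_0$.
Moreover, let $X^n$ be the stationary solution of \eqref{e.sde}. For any $0\le t_0\le\dots\le t_k$ and $f_0,\dots,f_k\in\cC$ we have
\begin{equation}\label{e.fdd}
\lim_{n\to\infty}\EE\prod_{i=0}^kf_i(X^n_{t_i})=\int f_0\,P_{t_1-t_0}\big(f_1\cdots P_{t_k-t_{k-1}}f_k\big)\,d\mu ,
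\end{equation}
and for any $h_1,\dots,h_k\in\cD$ the process $(X^n(h_1),\dots,X^n(h_k))$ converges in law in $C([0,\infty);\Rset^k)$.
\end{Theorem}

So the dynamics converge whenever the measures do, and the limit is a Markov process which depends on the approximation only through $\mu$.

The third result concerns large times.
Let $S_s(x)$ be the expectation of $\phi(0)\phi(x)$ under the measure \eqref{e.mu} with $a_n+s$ in place of $a_n$, and let $\chi_n(s)=\int S_sdx$ be the susceptibility.

\begin{Theorem}\label{t.3}
Assume that $\sup_n\chi_n(s)<\infty$ for every $s>0$, and that $L_n^{-3}\chi_n(0)\to0$.
Then $P_tu\to\int u\,d\mu$ in $L^2(\mu)$ as $t\to\infty$, for every $u\in L^2(\mu)$.
\end{Theorem}

Let $a_c(\lambda)$ be the critical mass, that is, the infimum of the masses for which the susceptibility is bounded uniformly in the mesh and in the volume (see \cite[Section 1]{BD}).
Theorem \ref{t.3} applies when $a_n$ decreases strictly to $a_c(\lambda)$ and $L_n$ grows fast enough.
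It therefore covers the critical field obtained from the high temperature side.

The form \eqref{e.form} has a long history.
In two dimensions it is closable by integration by parts \cite{AR}. The corresponding operator on cylinder functions is studied in \cite{DD} on the torus and in \cite{Na} on the plane.
In three dimensions no square integrable logarithmic derivative is available.
The closest earlier result is due to Zhu and Zhu \cite{ZZ2}, who proved closability on the torus at small coupling.
They used the pathwise solution of the singular equation, first constructed in \cite{Ha}, and its lattice approximation on the torus \cite{HM,ZZ1}.

On $\Rset^3$, certain non-local forms were shown to be closable in \cite{AKYY}, and tightness of the stationary lattice dynamics was proved in \cite{GH}.
Duch, Hairer, Yi and Zhao \cite{DHYZ} proved pathwise global well-posedness, and exponential ergodicity at small coupling.
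Bauerschmidt and Dagallier \cite{BD} proved a uniform log-Sobolev inequality, hence exponential relaxation, when $\chi_n(0)$ is bounded.
As far as we know, closability on $\Rset^3$ was open even at small coupling, and Theorems \ref{t.2} and \ref{t.3} are new.
We do not prove that our process coincides with the pathwise solution of \cite{DHYZ}, nor that $\mu$ is unique.

The measure equation and the uniqueness argument for Theorem \ref{t.2} follow Manca \cite{Ma}.
There, a Kolmogorov equation for measures has a unique solution by duality with the backward equation, once an explicit class of test functions is known to be a core.
The core is obtained from Gaussian smoothing, averaging in the smoothing parameter, and gradient bounds which are uniform over a family of regularized equations.
For \eqref{e.sde} we have no uniform pointwise gradient bound on the resolvent.
We smooth by conditioning on $Y_s$, where correlation inequalities provide such a bound.

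Conditioning on $Y_s$ is Eldan's stochastic localization \cite{El}, in the form given in \cite{EM}.
Lemma \ref{l.mono} is a variance conservation argument in the manner of \cite{CE}, and its input, the inequality of \cite{DSS} together with a susceptibility bound, is taken from \cite{BD}.
Theorem \ref{t.1}(ii) is an analogue of the formula of \cite{BBM}.
Theorem \ref{t.1}(iii) gives Mosco convergence in the sense of \cite{KS}; a stability theorem of this kind for log-concave measures is proved in \cite{ASZ}.
The main new steps are Proposition \ref{p.core} and Lemmas \ref{l.rep}, \ref{l.sharp} and \ref{l.local}.

Section 2 collects the estimates on the lattice. Theorems \ref{t.1}, \ref{t.2} and \ref{t.3} are proved in Sections 3, 4 and 5.

\section{Notations and preliminary results}
The norms of $L^2(\mu)$ and $L^2(\mu_n)$ are $\|\cdot\|$ and $\|\cdot\|_n$.
A quadratic form and its bilinear form are denoted by the same letter.
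Constants never depend on $n$, and we often omit this index.
Whenever test functions are fixed, $n$ is so large that their supports lie inside the fundamental domain.
By Hypothesis \ref{h.1}, $\|f\|_n\to\|f\|$ and $\cE_n(f)\to\cE(f)$ for $f\in\cC$.
Note also that $L^2(\mu)$ is separable and that $\cC$ is dense in it.

For $k\in(2\pi/L)\Zset^3\cap(-\pi/\eps,\pi/\eps]^3$ we set $\hat v(k)=\int e^{-ik\cdot x}v(x)dx$.
The symbol $\omega$ of $-\Delta_n$ satisfies $4|k|^2/\pi^2\le\omega(k)\le|k|^2$. Hence, for $\Lambda>0$ and $p>3/2$,
\begin{equation}\label{e.sums}
L^{-3}\sum_{0<\omega(k)<\Lambda}\omega(k)^{-1}\le C\sqrt\Lambda,\qquad
L^{-3}\sum_{\omega(k)\ge\Lambda}\omega(k)^{-p}\le C_p\Lambda^{3/2-p}.
\end{equation}
We denote by $\Pi_\Lambda$ the projection onto the modes with $\omega(k)<\Lambda$, and we set $\Pi_\Lambda^\perp=I-\Pi_\Lambda$.

\subsection{Correlation inequalities}
For $r\ge0$ and $y\in H_n$ let
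\begin{equation}\label{e.post}
\mu_{r,y}(d\phi)\propto\exp\big(\la y,\phi\ra-r|\phi|^2/2\big)\mu_n(d\phi).
\end{equation}
This is the measure \eqref{e.mu} with mass $a_n+r$ and external field $y$.
We denote covariances under it by $\Cov_{r,y}$, and we set $\Sigma_{r,y}(x,z)=\Cov_{r,y}(\phi(x),\phi(z))$.
We shall use the following known facts. For the classical ones see \cite{GJ}.
\begin{itemize}
\item[(C1)] Increasing functions are positively correlated under $\mu_{r,y}$ (FKG), and
$$0\le\Sigma_{r,y}(x,z)\le S_r(x-z)$$
(\cite{DSS}, \cite[Section 2]{BD}). By the Schur test, the operator $\Sigma_{r,y}$ has norm at most $\chi_n(r)$.
\item[(C2)] $S_r(x)$ is nonincreasing in the coefficients of $\phi^2$ and $\phi^4$ (Griffiths).
At zero field the four-point function is at most the sum over pairings (Lebowitz).
In particular $-\partial_rS_r\le S_r*S_r$, and $\int\phi(h)^4d\mu_n\le3(\int\phi(h)^2d\mu_n)^2$ for $h\ge0$.
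\item[(C3)] If $\int v\,dx=0$, then $\int e^{\la\phi,v\ra}d\mu_{r,0}\le\exp\big(\frac12\la v,(-\Delta_n)^{-1}v\ra\big)$ (Gaussian domination \cite{FSS}).
In particular $0\le\hat S_r(k)\le\min\{\chi_n(r),1/\omega(k)\}$.
\item[(C4)] There are $s_0\ge1$ and $q\in L^1([s_0,\infty))$, independent of $n$, such that $|\chi_n(s)-1/s|\le q(s)$ for $s\ge s_0$.
\end{itemize}
Fact (C4) is the small scale estimate of \cite[Section 4.1]{BD}, which rests on \cite{BFS}.
For fixed $\lambda$ and mass, that estimate states that for $t\le t_0$ the $L^1$ distance between $S_{1/t}$ and the kernel of $(1+1/t-\Delta_n)^{-1}$ is at most $p(t)$, uniformly in $\eps$ and $L$, where $\int_0^{t_0}t^{-2}p(t)dt<\infty$.
We apply it with $t=1/s$ to the masses $\inf a_n$ and $\sup a_n$, and use (C2).
We set
$$\kappa(s)=\int_s^\infty q(r)dr,\qquad \sigma_n=L_n^{-3}\chi_n(0).$$

\begin{Lemma}\label{l.two}
\begin{itemize}
\item[(i)] $\sup_n|s\chi_n(s)-1|\to0$ as $s\to\infty$. We enlarge $s_0$ so that $\chi_n(s)\le2/s$ for $s\ge s_0$.
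\item[(ii)] For $s\ge s_0$ we have $\int|x|^2S_sdx\le Cs^{-2}$ and $\int S_s^2dx\le Cs^{-1/2}$.
\item[(iii)] The sequences $\sigma_n$ and $\int\phi(h)^2d\mu_n$, $h\in\cD$, are bounded. Moreover, for $\Lambda>0$,
$$L^{-3}\int|\Pi_\Lambda\phi|^2d\mu_n\le\sigma_n+C\sqrt\Lambda.$$
\end{itemize}
\end{Lemma}
\begin{proof}
(i) Since $\chi_n$ is nonincreasing, for $\eta\in(0,1)$ and large $s$ we have
$$
\log(1+\eta)-\kappa(s)\le\eta s\chi_n(s)\le-\log(1-\eta)+\kappa((1-\eta)s).
$$
Let $s\to\infty$ and then $\eta\to0$.

(ii) Put $d_k(r)=\int(1-\cos k\cdot x)S_r\,dx=\chi_n(r)-\hat S_r(k)$. By (C2),
$$-d_k'\le\chi_n^2-\hat S_r(k)^2\le2\chi_nd_k.$$
So (C4) gives $s^2d_k(s)\le e^{2\kappa(s)}r^2d_k(r)$ for $r\ge s$.
If $r+b_n>0$, then by (C2) $S_r$ is bounded by the kernel of $(r+b_n-\Delta_n)^{-1}$, whence $d_k(r)\le\omega(k)/(r+b_n)^2$.
Letting $r\to\infty$ with $n$ fixed, we find $d_k(s)\le C|k|^2s^{-2}$.
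Now take $k$ of length $2\pi/L$ along the $i$-th axis and use $1-\cos(2\pi x_i/L)\ge8x_i^2/L^2$. This proves the first bound.
The second follows from Plancherel's identity, (C3) and \eqref{e.sums}, by splitting the sum at $\omega(k)=s$.

(iii) For $h\ge0$, (C2) and the Paley--Zygmund inequality show that $\phi(h)^2$ is at least half its mean with probability at least $1/12$.
Since $\phi(h)$ converges in law, the means are bounded.
The case of general $h$ follows because $S_0\ge0$.
By Plancherel's identity, $\sigma_n(\int h\,dx)^2\le\int\phi(h)^2d\mu_n$, so $\sigma_n$ is bounded.
The last bound follows from (C3) and \eqref{e.sums}.
\end{proof}

\subsection{Conditioning on a Gaussian observation}
Let $\phi$ be a square integrable random vector in a Euclidean space, let $B$ be an independent standard Brownian motion, and put $Y_r=r\phi+B_r$.
The conditional law of $\phi$ given $(Y_t)_{t\le r}$ is the tilted law \eqref{e.post} with $y=Y_r$.
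For bounded $u$ let $g_r(y)=\EE[u(\phi)|Y_r=y]$. This is a smooth function, and
\begin{equation}\label{e.filter}
\nabla g_r(y)=\Cov_{r,y}(u,\phi),\qquad d\big(g_r(Y_r)\big)=\la\nabla g_r(Y_r),d\tilde B_r\ra,
\end{equation}
where $\tilde B$ is the innovation Brownian motion (see \cite{LS}).
If $\phi$ has all moments, \eqref{e.filter} also holds for linear $u$.

When $\phi$ has law $\mu_n$ we write $V^n_r(u)=\EE(u(\phi)-g_r(Y_r))^2$ and $M_r=\EE[\phi|Y_r]$.
The law of $M_r$ is translation invariant, and $M_0=0$.

We shall need Newman's comparison \cite{Ne}.
Given $f\in\cC$, choose $\bar h\in\cD$ with $|Df(\phi)(x)|\le\bar h(x)$ for all $\phi$ and $x$.
The functions $\phi(\bar h)\pm f$ are increasing. So, by (C1), the function $g_r$ associated with $f$ satisfies
\begin{equation}\label{e.grad}
|\nabla g_r(y)(x)|\le(\Sigma_{r,y}\bar h)(x)\le(S_r*\bar h)(x).
\end{equation}

\begin{Lemma}\label{l.mono}
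Let $u\in D(\cE_n)$. Then $V^n_s(u)\le V^n_r(u)\exp\int_s^r\chi_n$ for $0\le s\le r$, and
\begin{equation}\label{e.mono}
sV^n_s(u)\le e^{\kappa(s)}\cE_n(u),\qquad s\ge s_0.
\end{equation}
\end{Lemma}
\begin{proof}
By density we may assume $u\in C_c^\infty(H_n)$. By \eqref{e.filter}, the Cauchy--Schwarz inequality and (C1),
$$
-\partial_rV^n_r(u)=\EE|\Cov_{r,Y_r}(u,\phi)|^2\le\chi_n(r)V^n_r(u).
$$
This proves the first claim, and with (C4) it gives $sV^n_s(u)\le e^{\kappa(s)}rV^n_r(u)$.
Finally, $rV^n_r(u)\le r\,\EE(u(\phi+B_r/r)-u(\phi))^2$, which tends to $\cE_n(u)$ as $r\to\infty$.
\end{proof}

\subsection{Regularity of the conditional mean}
The field $\phi$ has no pointwise values in the limit, but its conditional mean does.
We prove this by comparing two conditionally independent copies of $\phi$ with two independent ones.

\begin{Lemma}\label{l.rep}
For any $R>0$ there is $C_R$ such that
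\begin{equation}\label{e.reg}
\EE M_R(0)^2\le C_R,\qquad \EE(M_R(z)-M_R(0))^2\le C_R|z|^{1/4},\quad z\in\mathbb T_n.
\end{equation}
Moreover, for $0<R\le1$,
\begin{equation}\label{e.small}
\EE M_R(0)^2\le2\sigma_n+CR^{1/4}.
\end{equation}
\end{Lemma}
\begin{proof}
{\em Step 1: An inequality for Fourier multipliers.}
Fix $\Lambda>0$ and write $\Pi=\Pi_\Lambda$. Let $A$ be a nonnegative function of $-\Delta_n$ with $A\Pi=0$, and put $T=A+R\Pi^\perp$.
Assume that the symbol of $T$ satisfies $T(k)\le\omega(k)/2$. We claim that
\begin{equation}\label{e.rep}
\EE\la M_R,AM_R\ra\le R\,\EE|\Pi\phi|^2+\sum_{\omega(k)\ge\Lambda}\frac{T(k)^2}{\omega(k)^2}.
\end{equation}
Let $\gamma$ be the law of $B_R$, and set
$$\ell(v,y)=e^{\la y,v\ra-R|v|^2/2},\qquad Z(y)=\int\ell(\phi,y)\mu_n(d\phi).$$
Write $Y=Y_R$, and let $\phi'$ be a copy of $\phi$ which is conditionally independent of $\phi$ given $Y$.
The triple $(\phi,\phi',Y)$ has density $\ell(\phi,y)\ell(\phi',y)/Z(y)$ with respect to $\mu_n\otimes\mu_n\otimes\gamma$. Define
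$$
\Xi=\la\phi,A\phi'\ra+\log Z(Y)-\log\ell(\Pi\phi,Y)-\log\ell(\Pi\phi',Y).
$$
We have $\EE\log Z(Y)=\int Z\log Z\,d\gamma\ge0$ and $\EE\log\ell(\Pi\phi,Y)=\frac R2\EE|\Pi\phi|^2$. Hence
$$\EE\,\Xi\ge\EE\la M_R,AM_R\ra-R\,\EE|\Pi\phi|^2.$$
On the other hand, $\ell(\phi,y)=\ell(\Pi\phi,y)\ell(\Pi^\perp\phi,y)$ and $\int\ell(v,y)\ell(v',y)\gamma(dy)=e^{R\la v,v'\ra}$. So
$$
\EE e^\Xi=\iint e^{\la\phi,T\phi'\ra}\mu_n(d\phi)\mu_n(d\phi').
$$
Let $\zeta$ be a centred Gaussian vector with covariance $(-\Delta_n)^{-1}$ on the functions of mean zero.
Applying (C3) first to $\phi$ and then to $\phi'$, we find
\begin{align*}
\EE e^\Xi&\le\int e^{\frac12\la T\phi',(-\Delta_n)^{-1}T\phi'\ra}\mu_n(d\phi')=\EE\int e^{\la T\zeta,\phi'\ra}\mu_n(d\phi')\\
&\le\EE e^{\frac12\la T\zeta,(-\Delta_n)^{-1}T\zeta\ra}=\prod_{\omega(k)\ge\Lambda}\Big(1-\frac{T(k)^2}{\omega(k)^2}\Big)^{-1/2}.
\end{align*}
Since $-\frac12\log(1-t)\le t$ on $[0,1/4]$, Jensen's inequality gives \eqref{e.rep}.

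\smallskip\noindent
{\em Step 2: Conclusion.}
Take $A=(-\Delta_n)^{1/8}\Pi^\perp$, with $\Lambda=\Lambda(R)\geq1$ so large that the assumption on $T$ holds.
By \eqref{e.sums} with $p=7/4$ and Lemma \ref{l.two}(iii), the right-hand side of \eqref{e.rep} is at most $C_RL^3$.
Since $\EE|\Pi M_R|^2\le\EE|\Pi\phi|^2$, we obtain
$$L^{-3}\,\EE\la M_R,(1+(-\Delta_n)^{1/8})M_R\ra\le C_R.$$
Now \eqref{e.reg} follows from translation invariance and the bound $|e^{ik\cdot z}-1|^2\le4(|k||z|)^{1/4}$.

For $R\le1$ take $A=\sqrt R\,\Pi^\perp$ and $\Lambda=4\sqrt R$. Then \eqref{e.rep} and \eqref{e.sums} give
$$L^{-3}\EE|\Pi^\perp M_R|^2\le\sqrt R\,(\sigma_n+C\sqrt\Lambda)+C\sqrt{R/\Lambda}.$$
Adding $L^{-3}\EE|\Pi M_R|^2\le\sigma_n+C\sqrt\Lambda$, we get \eqref{e.small}.
\end{proof}

\section{Proof of Theorem \ref{t.1}}
The proof has four parts.
We first approximate by cylinder functions any $u$ for which $V_s(u)$ is small. We then prove closability.
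In the third part we pass to the limit in $V^n_s$, and in the last one we collect the results.

\subsection{Approximation by cylinder functions}
The next proposition uses only that $\phi(h)\in L^2(\mu)$ for $h\in\cD$. This follows from Lemma \ref{l.two}(iii) and Fatou's lemma.

\begin{Proposition}\label{p.core}
For any $u\in L^2(\mu)$ and $s,\eta>0$ there is $f\in\cC$ such that
$$
\|u-f\|^2\le V_s(u)+\eta,\qquad \cE(f)\le s\big(V_s(u)+\eta\big).
$$
\end{Proposition}
\begin{proof}
Since $V_s$ is a bounded quadratic form, we may assume $u\in\cC$. Put $v=V_s(u)+\eta$.
Choose $e_1,\dots,e_N\in\cD$, orthonormal in $L^2(\Rset^3)$, so that $u$ is a function of $X=(\phi(e_i))_{i\le N}$ and
$$\EE\Var\big(u\,|\,Y_s(e_1),\dots,Y_s(e_N)\big)<v.$$
We apply \eqref{e.filter} to $X$, with observation $U_r=rX+B_r$ in $\Rset^N$. It gives
$$
\int_s^\infty\EE|\nabla g_r(U_r)|^2dr\le\EE\big(u-g_s(U_s)\big)^2<v=\int_s^\infty\frac{sv}{r^2}\,dr.
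$$
So there is $r\ge s$ with $r^2\EE|\nabla g_r(U_r)|^2<sv$.

Set $F(x)=\EE g_r(rx+B_r)$ and $f=F(X)$. Since $g_r$ is bounded, $F\in C_b^\infty(\Rset^N)$, and so $f\in\cC$.
By Gaussian integration by parts, $\nabla F(X)=r\,\EE[\nabla g_r(U_r)|X]$ almost surely. Jensen's inequality now gives $\cE(f)\le sv$.
Finally, $f-u=\EE[g_r(U_r)-u|X]$, so that
$$\|f-u\|^2\le\EE(g_r(U_r)-u)^2\le\EE(g_s(U_s)-u)^2\le v.\qedhere$$
\end{proof}

\subsection{Closability}
We show that \eqref{e.mono} is asymptotically an equality on linear functions. This will replace the missing integration by parts formula.

\begin{Lemma}\label{l.sharp}
Let $h\in\cD$ and $l_h(\phi)=\phi(h)$. Then
$$\liminf_{s\to\infty}\,\liminf_{n\to\infty}\,sV^n_s(l_h)\ge|h|^2_{L^2(\Rset^3)}.$$
\end{Lemma}
\begin{proof}
Put $\bar S_r(x)=\EE\Sigma_{r,Y_r}(0,x)$ and $G_r(x)=\EE M_r(0)M_r(x)$.
Then $\bar S_r=S_0-G_r$ and $0\le\bar S_r\le S_r$. By \eqref{e.filter} and (C1),
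$$
\partial_rG_r(x)=\EE\int\Sigma_{r,Y_r}(0,z)\Sigma_{r,Y_r}(x,z)dz\le(S_r*S_r)(x).
$$
Using \eqref{e.reg} with $R=s_0$ and Lemma \ref{l.two}(ii), we get $G_t(x)\le G_t(0)\le C\sqrt t$ for $t\ge s_0$.
Since $S_0\ge S_t$, for $s_0\le t\le s$ we have
$$
0\le S_s-\bar S_s\le C\sqrt t+E,\qquad E:=S_s-S_t+\int_t^sS_r*S_r\,dr.
$$
By (C2), $E\ge0$.

Fix $N\ge1$ and take $t=s/N^8$. By Lemma \ref{l.two}(i),
$$
s\int E\,dx=s\Big(\chi_n(s)-\chi_n(t)+\int_t^s\chi_n^2\,dr\Big)\longrightarrow1-N^8+(N^8-1)=0
$$
as $s\to\infty$, uniformly in $n$.
We use the bound $C\sqrt t+E$ on the ball $|x|\le N/\sqrt s$, whose lattice volume is at most $CN^3s^{-3/2}$ for large $n$.
Outside this ball we use $S_s-\bar S_s\le S_s$ and Lemma \ref{l.two}(ii). This gives
$$
\limsup_{s\to\infty}\,\limsup_{n\to\infty}\,s\int(S_s-\bar S_s)dx\le CN^{-1}+CN^{-2}.
$$
As $N$ is arbitrary, $\liminf_s\liminf_ns\int\bar S_sdx\ge1$. To conclude, note that by Lemma \ref{l.two}(ii)
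$$
V^n_s(l_h)=|h|^2\int\bar S_sdz-\frac12\int\bar S_s(z)\,|h(\cdot+z)-h|^2dz\ge|h|^2\int\bar S_sdz-C_hs^{-2},
$$
where the norms are those of $H_n$.
\end{proof}

We now prove Theorem \ref{t.1}(i). Fix $h\in\cD$ and $s\ge s_0$.
By \eqref{e.mono} the form $\mathcal Q_n=e^{\kappa(s)}\cE_n-sV^n_s$ is nonnegative.
By Lemma \ref{l.sharp}, $\delta(s):=\limsup_n\mathcal Q_n(l_h)$ tends to $0$ as $s\to\infty$.
For $f\in\cC$, the Cauchy--Schwarz inequality for $\mathcal Q_n$ and for $V^n_s$ yields
$$
e^{\kappa(s)}|\cE_n(f,l_h)|\le s\|f\|_n\,\chi_n(s)^{1/2}|h|+\big(e^{\kappa(s)}\cE_n(f)\,\mathcal Q_n(l_h)\big)^{1/2}.
$$
Letting $n\to\infty$, we find
\begin{equation}\label{e.ibp}
\Big|\int\la Df,h\ra d\mu\Big|\le\sqrt{2s}\,|h|\,\|f\|+\big(\delta(s)\cE(f)\big)^{1/2}.
\end{equation}
Suppose that $f_j\in\cC$, $f_j\to0$ in $L^2(\mu)$ and $Df_j\to v$ in $L^2(\mu;L^2(\Rset^3))$.
For $g\in\cC$ we have $gf_j\to0$ and $D(gf_j)\to gv$.
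Apply \eqref{e.ibp} to $gf_j$, and let first $j\to\infty$ and then $s\to\infty$. We obtain $\int g\la v,h\ra d\mu=0$.
Since $g$ and $h$ are arbitrary, $v=0$.
This proves closability. Applied to a constant sequence, it also shows that $Df$ depends only on the $\mu$-class of $f$.

\subsection{Passage to the limit in the conditional variance}
The lattice observation contains high frequencies and distant regions which are not visible in the limit.
The next lemma shows that they carry no additional information about a cylinder function.

\begin{Lemma}\label{l.local}
For $f\in\cC$ and $s\ge s_0$ we have $V_s(f)\le\liminf_nV^n_s(f)$.
\end{Lemma}
\begin{proof}
{\em Step 1: Two regularizations.}
Let $g(y)=\int fd\mu_{s,y}$. By \eqref{e.grad} and Lemma \ref{l.two}, there is a function $w\geq 0$ on $\mathbb T_n$ such that
\begin{equation}\label{e.w}
|\nabla g(y)(x)|\le w(x)\quad\text{for all }y,x,\qquad\int(1+|x|^2)w(x)dx\le C.
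\end{equation}
Here and below, constants may depend on $f$ and $s$.

Fix $R\ge1$. Let $Y'=R\phi+B'_R$ be a second observation with independent noise, and put $\tilde f=f(Y'/R)$.
Since $f$ is a Lipschitz function of finitely many coordinates, $\EE(\tilde f-f(\phi))^2\le C/R$.

Fix $\delta\in(0,1)$. Choose nonzero nonnegative $\psi_1,\dots,\psi_N\in\cD$ with supports of diameter at most $\delta$, such that $\sum\psi_i\le1$, with equality on $\{|x|\le1/\delta\}$.
For large $n$ define an operator on $H_n$ by
$$Qv=\sum_i\psi_i\frac{\la v,\psi_i\ra}{\la1,\psi_i\ra}.$$
It is symmetric, and $0\le Q\le I$ by the Cauchy--Schwarz inequality.
The value $Qv(x)$ is the integral of $v$ against a sub-probability measure supported within distance $\delta$ of $x$. This is a probability measure if $|x|\le1/\delta$.
Therefore \eqref{e.reg} and \eqref{e.w} give
\begin{equation}\label{e.IQ}
\int w(x)\,\EE\big|\big((I-Q)M_{R+s}\big)(x)\big|\,dx\le C_R(\delta^{1/8}+\delta^2).
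\end{equation}

\smallskip\noindent
{\em Step 2: Interpolation.}
For $\theta\in[0,1]$ put
$$T_\theta=Q+\theta(I-Q),\qquad Y^\theta=sT_\theta\phi+B_s,\qquad J(\theta)=\EE\big(\tilde f-g(Y^\theta)\big)^2.$$
Then
$$
J'(\theta)=-2s\,\EE\Big[\big(\tilde f-g(Y^\theta)\big)\big\la\nabla g(Y^\theta),(I-Q)\phi\big\ra\Big].
$$
Since $0\le T_\theta\le I$, there is an independent centred Gaussian vector $\zeta_\theta$ with covariance $s(I-T_\theta^2)$.
The triple $(\phi,Y',Y^\theta)$ has the same law as $(\phi,Y',T_\theta Y_s+\zeta_\theta)$.
After this substitution, all factors in $J'(\theta)$ other than $\phi$ are functions of $(Y',Y_s,\zeta_\theta)$.
So we may replace $\phi$ by its conditional mean given these variables.
By Bayes' formula this is the mean of $\mu_{R+s,\,Y'+Y_s}$, which has the law of $M_{R+s}$.
By \eqref{e.w} and \eqref{e.IQ} we conclude that $|J'(\theta)|\le C_R\delta^{1/8}$.

We have $J(1)\le V^n_s(f)+CR^{-1/2}$ and $J(0)\ge\EE(f(\phi)-g(QY_s+\zeta_0))^2-CR^{-1/2}$.
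The vector $QY_s$ is a function of the variables $\la Y_s,\psi_i\ra$, and $\zeta_0$ is independent of $(\phi,Y_s)$. Hence
\begin{equation}\label{e.fin}
\EE\Var\big(f(\phi)\,\big|\,\la Y_s,\psi_i\ra,\ i\le N\big)\le V^n_s(f)+CR^{-1/2}+C_R\delta^{1/8}.
\end{equation}

\smallskip\noindent
{\em Step 3: Conclusion.}
Choose an $L^2(\Rset^3)$-orthonormal basis of the span of the $\psi_i$.
In this basis the observation in \eqref{e.fin} is $s$ times a fixed finite family of coordinates of $\phi$, plus a Gaussian vector whose covariance tends to $sI$.
Let $p_n$ be its density, and let $p_n^f$ be its density with the weight $f(\phi)$.
By Hypothesis \ref{h.1}, both converge pointwise to the corresponding densities $p>0$ and $p^f$ for $\mu$.

The left-hand side of \eqref{e.fin} equals $\|f\|_n^2-\int(p_n^f)^2/p_n$.
Since $(p^f_n)^2/p_n\le\|f\|_\infty^2p_n$ and $p_n\to p$ in $L^1$, it converges to the same expression for $\mu$.
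That expression is at least $V_s(f)$. Now let $\delta\to0$ and then $R\to\infty$.
\end{proof}

\begin{Proposition}\label{p.lsc}
If $u_n$ converges weakly to $u$ and $s\ge s_0$, then $V_s(u)\le\liminf_nV^n_s(u_n)$.
\end{Proposition}
\begin{proof}
We write $\EE_n$ for expectations on the lattice. Fix $f\in\cC$ and $\eta>0$.
Choose a cylinder function $\Psi=\Psi(Y_s)$ with $\EE(\Psi-\EE[f|Y_s])^2\le\eta^2$.
By orthogonality and Hypothesis \ref{h.1},
$$
V^n_s(f)+\EE_n\big(\Psi-\EE_n[f|Y_s]\big)^2=\EE_n(f-\Psi)^2\longrightarrow\EE(f-\Psi)^2\le V_s(f)+\eta^2.
$$
Together with Lemma \ref{l.local}, this shows that $\limsup_n\EE_n(\Psi-\EE_n[f|Y_s])^2\le\eta^2$.
As $\eta$ is arbitrary, it also shows that $V^n_s(f)\to V_s(f)$.

Consequently $V^n_s(u_n,f)=\EE_n[u_n(f-\EE_n[f|Y_s])]$ differs from $\EE_n[u_n(f-\Psi)]$ by at most $C\eta$ for large $n$.
The functions $\EE_n[\Psi|\phi]$ converge uniformly in $\phi$ to the cylinder function $\EE[\Psi|\phi]$, because the covariances of the noise converge.
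So $\EE_n[u_n(f-\Psi)]\to\EE[u(f-\Psi)]$, and this limit differs from $V_s(u,f)$ by at most $\eta\|u\|$.
Hence $V^n_s(u_n,f)\to V_s(u,f)$, and
$$
\liminf_nV^n_s(u_n)\ge\lim_n\big(2V^n_s(u_n,f)-V^n_s(f)\big)=2V_s(u,f)-V_s(f).
$$
Let $f\to u$ in $L^2(\mu)$.
\end{proof}

\subsection{Conclusion of the proof}
By Proposition \ref{p.lsc} and \eqref{e.mono}, if $u_n$ converges weakly to $u$ then
\begin{equation}\label{e.key}
sV_s(u)\le e^{\kappa(s)}\liminf_n\cE_n(u_n),\qquad s\ge s_0.
\end{equation}
Taking $u_n=u\in\cC$ and passing to the closure, we get $\limsup_ssV_s(u)\le\cE(u)$ for all $u\in D(\cE)$.

Conversely, let $c=\liminf_ssV_s(u)$ be finite.
Apply Proposition \ref{p.core} with $\eta=s^{-2}$ along a sequence $s\to\infty$ which realizes $c$.
We obtain $f_j\in\cC$ with $f_j\to u$ and $\limsup_j\cE(f_j)\le c$.
A closed form is lower semicontinuous, so $u\in D(\cE)$ and $\cE(u)\le c$.
This proves (ii). Statement (iii) follows from (ii) and \eqref{e.key}. \qed

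\section{Proof of Theorem \ref{t.2}}
\subsection{Existence and uniqueness of the solution}
By the spectral theorem, $\rho_t=P_t\rho_0$ gives a solution. For uniqueness we may assume $\rho_0=0$.
Since $\cC$ is a core for $\cE$, \eqref{e.meas} extends to all $f\in D(\cE)$.
Let $\Theta_N$ be the spectral projection of $-K$ on $[0,N]$. Then
$$\Theta_N\rho_t=\int_0^tK\Theta_N\rho_r\,dr,$$
and the operator $K\Theta_N$ is bounded.
Fix $T>0$ and $g=\Theta_Ng$, and consider the solution $P_{T-t}g$ of the backward equation.
The function $t\mapsto\int\rho_tP_{T-t}g\,d\mu$ has zero derivative, so $\int\rho_Tg\,d\mu=0$.
Such functions $g$ are dense as $N$ varies, whence $\rho_T=0$.

\subsection{Convergence of the lattice dynamics}
\begin{Lemma}\label{l.bil}
If $u_n$ converges weakly to $u$ and $\sup_n\cE_n(u_n)\le c<\infty$, then $\cE_n(u_n,g)\to\cE(u,g)$ for all $g\in\cC$.
\end{Lemma}
\begin{proof}
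Apply Theorem \ref{t.1}(iii) to $u_n+\theta g$, $\theta\in\Rset$. Since $\cE_n(g)\to\cE(g)$, we get
$$\cE(u)+2\theta\cE(u,g)\le c+\liminf_n2\theta\cE_n(u_n,g).$$
Divide by $|\theta|$ and let $\theta\to\pm\infty$.
\end{proof}

Fix $f\in\cC$ and put $\rho^n_t=P^n_tf$. Then $\|\rho^n_t\|_n\le\|f\|_\infty$ and $\cE_n(\rho^n_t)\le\cE_n(f)\le C$. Moreover,
\begin{equation}\label{e.measn}
\int g\rho^n_t\,d\mu_n-\int gf\,d\mu_n=-\int_0^t\cE_n(\rho^n_r,g)dr,\qquad g\in\cC.
\end{equation}
The left-hand side is therefore Lipschitz in $t$, uniformly in $n$.
We apply the Arzel\`a--Ascoli theorem to a countable dense set of functions $g$.
It shows that every subsequence has a further subsequence along which $\rho^n_t$ converges weakly for every $t$, to a weakly continuous family $\rho_t$.

By Theorem \ref{t.1}(iii), $\rho_t\in D(\cE)$ and $\cE(\rho_t)\le C$.
By Lemma \ref{l.bil} and dominated convergence, \eqref{e.measn} passes to the limit.
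So $\rho_t\mu$ solves the measure equation with $\rho_0=f$, and by uniqueness $\rho_t=P_tf$.
Thus the whole sequence $P^n_tf$ converges weakly to $P_tf$. In addition,
$$\|P^n_tf\|_n^2=\int fP^n_{2t}f\,d\mu_n\longrightarrow\int fP_{2t}f\,d\mu=\|P_tf\|^2.$$

Say that $u_n$ converges {\em strongly} to $u$ if $\|u_n-g\|_n\to\|u-g\|$ for all $g\in\cC$.
We have just shown that $P^n_tf$ converges strongly to $P_tf$ for $f\in\cC$.
Let $u_n$ converge strongly to $u$.
Approximating $u$ by cylinder functions, and using that $P^n_t$ and $P_t$ are contractions, we see that $P^n_tu_n$ converges strongly to $P_tu$.
In the same way $fu_n$ converges strongly to $fu$ for $f\in\cC$.
Now \eqref{e.fdd} follows by induction from the Markov property of $X^n$.

It remains to prove tightness.
By the forward--backward martingale decomposition \cite{LZ}, $X^n_t(h)-X^n_r(h)$ is the mean of two centred Gaussian variables of variance $2|h|^2|t-r|$.
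So its fourth moment is at most $C_h|t-r|^2$, and Kolmogorov's criterion applies. \qed

\section{Proof of Theorem \ref{t.3}}
Let $0<s\le1$. Since $\chi_n$ is nonincreasing and $\sup_n\chi_n(s)<\infty$, Lemma \ref{l.mono} gives a constant $C_s$ such that
$$V^n_s(u)\le e^{s_0\chi_n(s)}V^n_{s_0}(u)\le C_s\,\cE_n(u),\qquad u\in D(\cE_n).$$
Let $f\in\cC$ with $|f|\le1$, and let $g_r$ and $\bar h$ be as in \eqref{e.grad}.
By \eqref{e.filter}, \eqref{e.grad} and \eqref{e.small},
\begin{align*}
\Var g_s(Y_s)&=\int_0^s\EE|\nabla g_r(Y_r)|^2dr\le\int_0^s\EE|\Sigma_{r,Y_r}\bar h|^2dr\\
&=\EE\la M_s,\bar h\ra^2\le C_f(\sigma_n+s^{1/4}).
\end{align*}
By the spectral theorem, $\cE_n(P^n_tf)\le1/t$. Conditioning on $Y_s$, we therefore find
\begin{align*}
\Cov_{\mu_n}(f,P^n_tf)&=V^n_s(f,P^n_tf)+\Cov\big(g_s(Y_s),\EE[P^n_tf\,|\,Y_s]\big)\\
&\le(C_s/t)^{1/2}+\big(C_f(\sigma_n+s^{1/4})\big)^{1/2}.
\end{align*}
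By assumption $\sigma_n\to0$. Letting $n\to\infty$ and using Theorem \ref{t.2}, we obtain
$$
\Big\|P_{t/2}f-\int fd\mu\Big\|^2=\Cov_\mu(f,P_tf)\le(C_s/t)^{1/2}+C_f^{1/2}s^{1/8}.
$$
Now let $t\to\infty$ and then $s\to0$. This proves the theorem for cylinder functions, and the general case follows by density. \qed

\end{document}
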